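\documentclass{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Z}{\mathbb{Z}}
\De­clareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Gorenstein Rings of Countable Cohen--Macaulay Type Are Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Cohen--Macaulay local ring has \emph{countable Cohen--Macaulay type} if its indecomposable maximal Cohen--Macaulay modules form countably many isomorphism classes. We prove the folklore conjecture that a Gorenstein ring of this type with uncountable residue field is a hypersurface. More precisely, a Gorenstein ring that is not a hypersurface and has infinite residue field $k$ has at least $|k|$ indecomposables in each of infinitely many multiplicities. One step of the proof is phrased in terms of an \emph{Euler function}, in the sense of Bauer and Fluhr, on the abelianization of the singularity category. On the way we show that the stable cohomology algebra of such a ring splits. Without the Gorenstein hypothesis, we prove that in dimension at least two finite type implies \emph{minimal multiplicity}, and so does countable type over an uncountable residue field.
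\end{abstract}

\section{Introduction}

By a theorem of Herzog \cite{Her78}, a Gorenstein local ring with finitely many indecomposable maximal Cohen--Macaulay (MCM) modules is a \emph{hypersurface}: its completion is a quotient of a regular local ring by a principal ideal. Buchweitz, Greuel, and Schreyer \cite{BGS87} classified the complex hypersurfaces of finite and of countable Cohen--Macaulay type. Their result left open whether Herzog's theorem extends to countable type. That it does is a folklore conjecture, recorded in \cite{KLT20} and studied for graded rings in \cite{Sto14}. Here the residue field has to be uncountable, since every artinian local ring with finite residue field has countable type.

Throughout, $(R,\m,k)$ is a commutative noetherian Cohen--Macaulay local ring of dimension $d$, and modules are finitely generated. We write $\mu(X)$, $e(X)$, and $\Omega X$ for the minimal number of generators, the multiplicity, and the minimal syzygy of $X$. In Section~\ref{sec:families} we prove the following.

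\begin{thm}\label{thm:main}
Suppose $R$ is Gorenstein, $R$ is not a hypersurface, and $k$ is infinite. Then for infinitely many integers $N$ there are at least $|k|$ pairwise non-isomorphic indecomposable MCM modules of multiplicity $N$, all locally free on the punctured spectrum.
\end{thm}

There is no assumption on completeness, the characteristic, or the singular locus. The cases $d\le1$ are classical, so the content of the theorem lies in $d\ge2$. It confirms the conjecture.

\begin{cor}\label{cor:hyper}
A Gorenstein local ring of countable Cohen--Macaulay type with uncountable residue field is a hypersurface.
\end{cor}

Now a singular complete hypersurface over $\mathbb{C}$ has finite type iff it is of type $A_n$, $D_n$, $E_6$, $E_7$, or $E_8$. It has countably infinite type iff it is one of the non-isolated singularities $A_\infty$ and $D_\infty$ \cite{BGS87,Kno87}. Moreover, an isolated complex hypersurface singularity of infinite type has infinitely many indecomposable MCM modules in each of infinitely many multiplicities \cite{Die87}. Combining these results with Theorem~\ref{thm:main} we obtain the following.

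\begin{cor}\label{cor:complex}
Let $R$ be a complete Gorenstein local $\mathbb{C}$-algebra with residue field $\mathbb{C}$.
\begin{enumerate}
\item $R$ has countable type iff it is regular or a hypersurface of type $A_n$, $D_n$, $E_6$, $E_7$, $E_8$, $A_\infty$, or $D_\infty$.
\item If $R$ is an isolated singularity of countable type, then it has finite type.
\item If $R$ is an isolated singularity of infinite type, then there are infinitely many indecomposable MCM modules in each of infinitely many multiplicities.
\end{enumerate}
\end{cor}

Part (2) answers a question of Huneke and Leuschke \cite{HL03} for these rings, and part (3) is the second Brauer--Thrall conjecture for them.

We obtain our modules from syzygies of finite length modules $M_t$, where $t$ parametrizes directions in the tangent cone. The difficulty is that passing to syzygies may erase the parameter. We recover $t$ by showing that a certain element $y\in\m$ acts non-trivially on $M_t$ in the singularity category.

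The cone of $y\colon M_t\to M_t$ does not depend on $t$ apart from its size, and its class in the Grothendieck group of the singularity category is zero. We therefore count the shifts of $k$ among its direct summands. We phrase this count in the abelianization, where the cokernel of $y$ exists and has an Euler function in the sense of Bauer and Fluhr \cite{BF22}. This function can be computed from the cone alone. Its value at the residue field is positive, whereas it would be zero if $y$ acted trivially.

\subsection{Minimal Multiplicity of Cohen--Macaulay Rings}

Recall that $R$ has \emph{minimal multiplicity} if $e(R)=\mu(\m)-d+1$. Leuschke and Wiegand \cite[Chapter 7]{LW12} conjecture that this holds for every ring of finite type and dimension at least two. The invariant that recovers $t$ makes sense without the Gorenstein hypothesis, and in Section~\ref{sec:curves} we use it to prove the following.

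\begin{thm}\label{thm:minmult}
Suppose $d\ge2$, $k$ is infinite, and $R$ does not have minimal multiplicity. Then there are at least $|k|$ pairwise non-isomorphic indecomposable MCM modules of one and the same multiplicity.
\end{thm}

\begin{cor}\label{cor:minmult}
Let $d\ge2$. If $R$ has finite type, or if $k$ is uncountable and $R$ has countable type, then $R$ has minimal multiplicity.
\end{cor}

In this generality we replace the Euler function by a lifting argument on the blow-up of $\m$. For $d\ge2$ this gives a second proof of Corollary~\ref{cor:hyper}, but it does not give the unbounded multiplicities of Theorem~\ref{thm:main}. We do not settle the question of Huneke and Leuschke for non-Gorenstein rings of minimal multiplicity.

\subsection{Related Work}

The closest earlier results concern standard graded rings. Eisenbud and Herzog \cite{EH88} restricted the $h$-vectors of rings of graded finite type by taking syzygies of a varying artinian quotient. Stone \cite{Sto14} extended this to graded countable type, obtaining the hypersurface property in dimension one and minimal multiplicity for non-Gorenstein rings of dimension greater than two. Faenzi and Pons-Llopis \cite{FP21} determined the graded representation type of reduced arithmetically Cohen--Macaulay projective schemes. These arguments make essential use of the grading. We take from \cite{EH88} the use of syzygies of a family, and from \cite{BGS87} the idea of separating MCM modules by ideals attached to them. For local rings, the second Brauer--Thrall conjecture was known for isolated hypersurface singularities and in dimension one; see \cite{Die87,LW12}. To our knowledge, Corollaries~\ref{cor:hyper} and~\ref{cor:minmult} were open for local rings of arbitrary dimension.

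The abelianization of a triangulated category is due to Freyd and Verdier; see \cite{Kra07}. Bauer and Fluhr \cite{BF22} use it to categorify extended persistence diagrams. They resolve a functor by repeating a distinguished triangle with shifts, and they observe that the alternating sum of its Betti functions is finite at each point. Section~\ref{sec:euler} transfers this construction to the singularity category, with the shifts of $k$ in the role of their indecomposable blocks.

For Theorem~\ref{thm:main} we need a splitting of the stable cohomology algebra of $k$. Martsinkovsky \cite{Mar96} showed that $\Ext_R^*(k,k)$ embeds in this algebra when $R$ is singular. Avramov and Veliche \cite{AV07} obtained a splitting when $\Ext_R^*(k,k)$ has depth at least two, in analogy with a result of Benson and Carlson \cite{BC92} on finite groups. Theorem~\ref{thm:split} needs no depth hypothesis. Finally, the extensions of Section~\ref{sec:curves} are closely related to the weak liftings of Auslander, Ding, and Solberg \cite{ADS93}.

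\subsection{Outline}

In Section~\ref{sec:directions} we define the direction of a module. In Section~\ref{sec:split} we split stable cohomology, which allows us to define Euler functions in Section~\ref{sec:euler}. In Section~\ref{sec:families} we construct the modules $M_t$ and prove Theorem~\ref{thm:main}. In Section~\ref{sec:curves} we prove Theorem~\ref{thm:minmult} and its corollary. The appendices state the facts we use about singularity categories and Ext algebras.

\section{Directions of Modules}\label{sec:directions}

Suppose $k$ is infinite and $d\ge2$, and let $G=\bigoplus_j\m^j/\m^{j+1}$. By Noether normalization we may choose minimal generators $x_1,\dots,x_r$ of $\m$ such that $G$ is finite over the polynomial subring $k[\bar x_1,\dots,\bar x_d]$. Then $x_1,\dots,x_d$ is a regular sequence generating a reduction of $\m$. Thus $e(X)$ is the length of $X/(x_1,\dots,x_d)X$ for any MCM module $X$, and
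\begin{equation}\label{eq:mult}
\mu(X)\le e(X)\le\mu(X)\,e(R).
\end{equation}
We fix a lift $\tilde a\in R$ of each $a\in k$. For $t=(t_2,\dots,t_d)\in k^{d-1}$ we put
\[
y:=x_1\qquad\text{and}\qquad w_i(t):=x_i-\tilde t_i\,y\quad(2\le i\le d).
\]

\begin{dfn}
The \emph{stable annihilator} $\mathfrak a(X)$ of a module $X$ is the ideal of all $a\in R$ such that $a\cdot\mathrm{id}_X$ factors through a free module. We say that $X$ \emph{has direction} $t$ if $y\notin\mathfrak a(X)$ and $w_i(t)\in\mathfrak a(X)$ for all $i$.
\end{dfn}

As $\Omega$ is an $R$-linear functor on the stable module category, any element that annihilates $M$ lies in $\mathfrak a(\Omega^jM)$ for all $j$.

\begin{lem}\label{lem:direction}
A module has at most one direction. If it has direction $t$, then so does one of its indecomposable summands.
\end{lem}

\begin{proof}
If $s_i\ne t_i$, then $w_i(s)-w_i(t)$ is a unit multiple of $y$. This proves the first claim. The second follows from $\mathfrak a(X\oplus X')=\mathfrak a(X)\cap\mathfrak a(X')$.
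\end{proof}

\section{A Splitting of Stable Cohomology}\label{sec:split}

In Sections~\ref{sec:split} to~\ref{sec:families} we assume that $R$ is Gorenstein and not a hypersurface. Let $\T$ be its singularity category, as in Appendix~\ref{app:sing}. We consider the graded $k$-algebras
\[
A:=\bigoplus_n\Ext_R^n(k,k)\qquad\text{and}\qquad\cS:=\bigoplus_n\Hom_\T(k,k[n]),
\]
and we put $b_n:=\dim A^n$. The natural homomorphism $\iota\colon A\to\cS$ is bijective in degrees greater than $d$. Let $\eta_1,\eta_2\in A^2$ be as in Corollary~\ref{cor:growth}.

Let $I\subseteq\cS$ be the span of all homogeneous $u$ with $u\,\cS^m=0$ for all $m\gg0$. This is a two-sided graded ideal.

\begin{lem}\label{lem:I}
We have $\iota^{-1}(I)=0$. Moreover, for $n\le d$ the codimension of $I^n$ in $\cS^n$ is at most $c:=\max(b_{d+1},b_{d+2})$.
\end{lem}

\begin{proof}
If $\iota(a)\in I$, then $a\eta_1^j=0$ for large $j$, hence $a=0$.

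Now let $n\le d$ and choose $j$ with $n+2j\in\{d+1,d+2\}$. It suffices to show that the kernel of left multiplication $\eta_1^j\colon\cS^n\to\cS^{n+2j}$ lies in $I$. Suppose $\eta_1^ju=0$, and let $s\in\cS^m$ with $m>d-n$. Then $us$ lies in $\cS^{n+m}=A^{n+m}$ and is annihilated on the left by $\eta_1^j$. Thus $us=0$.
\end{proof}

Let $L:=\{v\in\cS\mid Iv=0\}$, which is again a two-sided graded ideal.

\begin{lem}\label{lem:L}
We have $\dim L^m=\dim\cS^{d-1-m}-\dim I^{d-1-m}$ for all $m$, and $L\subseteq I$.
\end{lem}

\begin{proof}
We use the perfect pairing $(u,v)\mapsto\tr(uv)$ of Proposition~\ref{prp:duality}. Suppose $v\in\cS^m$ is orthogonal to $I^{d-1-m}$. For homogeneous $u\in I$ and $s\in\cS$ of complementary degree we have $\tr(s\cdot uv)=\tr(su\cdot v)=0$, hence $uv=0$. So $L^m$ is the orthogonal complement of $I^{d-1-m}$, which proves the formula.

By Lemma~\ref{lem:I} it follows that $\dim L^m\le c$ for all $m>d$. If $L$ contained a non-zero element of degree $m>d$, then $\dim L^{m+2j}\ge j+1$ for all $j$ by Corollary~\ref{cor:growth}. Thus $L^m=0$ for $m>d$. For homogeneous $v\in L$ and large $m$ we conclude that $v\,\cS^m=0$, so $v\in I$.
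\end{proof}

\begin{thm}\label{thm:split}
The homomorphism $\iota$ is injective, $\cS=A\oplus I$, and $I\cdot I=0$.
\end{thm}

\begin{proof}
Injectivity and $A\cap I=0$ follow from Lemma~\ref{lem:I}. Let $n+n'=d-1$ and $s:=\dim\cS^n=\dim\cS^{n'}$. Then
\[
s=\dim L^n+\dim I^{n'}\le\dim I^n+\dim I^{n'}\le(s-b_n)+(s-b_{n'})\le s,
\]
by Lemma~\ref{lem:L}, by $A\cap I=0$, and by Lemma~\ref{lem:bound}. So equality holds throughout. This gives $\cS^n=A^n\oplus I^n$ and $L^n=I^n$.
\end{proof}

\begin{cor}\label{cor:local}
The ring $\End_\T(k)$ is local with residue field $k$, the objects $k[j]$ for $j\in\Z$ are pairwise non-isomorphic, and $I^m=0$ for $m>d$.
\end{cor}

\begin{proof}
We have $\cS^0=k\oplus I^0$ with $I^0$ of square zero. An isomorphism between distinct shifts of $k$ would give a unit of negative degree in $\cS$, but all elements of negative degree lie in $I$. The last claim follows from $\cS^m=A^m$ for $m>d$.
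\end{proof}

\section{Euler Functions on the Abelianization}\label{sec:euler}

Let $\T_0\subseteq\T$ be the thick subcategory generated by $k$. It contains all modules of finite length, and its Hom modules have finite length. Let $\mathcal C$ be the abelian category of additive contravariant functors from $\T_0$ to abelian groups. The functors $h(Z):=\Hom_\T(-,Z)$ are projective in $\mathcal C$. The cokernels of maps between them are the \emph{finitely presented} functors, and these form the abelianization of $\T_0$.

By Corollary~\ref{cor:local}, the morphisms to $k[j]$ that are not split epimorphisms form a subfunctor of $h(k[j])$. We denote the quotient by $S_j$. Its values are finite-dimensional vector spaces over $k$. For an object $Z$ of $\T_0$ we define
\[
\beta(Z)\colon\Z\to\mathbb N_0,\qquad j\mapsto\dim S_j(Z)=\dim\mathrm{Nat}(h(Z),S_j).
\]
Then $\beta$ is additive on direct sums and $\beta(Z[1])(j)=\beta(Z)(j-1)$. Moreover, $\beta(Z)(j)\ne0$ iff $k[j]$ is a direct summand of $Z$. By Corollary~\ref{cor:local}, $\beta(k)$ is the indicator function of $\{0\}$.

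\begin{lem}\label{lem:support}
The function $\beta(Z)$ has finite support.
\end{lem}

\begin{proof}
If $\beta(Z)(j)\neq0$, then $Z\cong k[j]\oplus Z'$. The module $\End_\T(Z')$ has smaller length than $\End_\T(Z)$, so we conclude by induction.
\end{proof}

\begin{dfn}
The \emph{Euler function} of a finitely presented functor $F$ is
\[
\chi(F)\colon\Z\to\Z,\qquad j\mapsto\sum_{n\ge0}(-1)^n\dim\Ext^n_{\mathcal C}(F,S_j).
\]
\end{dfn}

The next lemma shows that this sum is finite. It is the counterpart of the formula for Euler functions in \cite[Section 7]{BF22}.

\begin{lem}\label{lem:euler}
Let $f\colon X\to Y$ be a morphism in $\T_0$ with cone $C$, and let $F=\coker h(f)$. Then
\[
\chi(F)(j)=\sum_{i\ge0}(-1)^i\bigl(\beta(Y)(j+i)-\beta(X)(j+i)+\beta(C)(j+i+1)\bigr).
\]
\end{lem}

\begin{proof}
Rotating the distinguished triangle of $f$ gives a projective resolution $h(Z_\bullet)$ of $F$ with
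\[
Z_{3i}=Y[-i],\qquad Z_{3i+1}=X[-i],\qquad Z_{3i+2}=C[-i-1].
\]
So $\Ext^\bullet_{\mathcal C}(F,S_j)$ is the cohomology of the complex $S_j(Z_\bullet)$. By Lemma~\ref{lem:support} this complex has finite total dimension. Its Euler characteristic is the stated sum.
\end{proof}

\begin{cor}\label{cor:euler}
Let $f$ be an endomorphism of an object $Z$ of $\T_0$ whose cone is isomorphic to $k^n\oplus k^n[1]$ with $n\ge1$. If $k$ is not a direct summand of $Z$, then $f\ne0$.
\end{cor}

\begin{proof}
The contributions of source and target cancel in Lemma~\ref{lem:euler}, so $\chi(\coker h(f))(0)=n$. On the other hand $h(Z)$ is projective, so $\chi(h(Z))(0)=\beta(Z)(0)=0$. Thus $\coker h(f)\not\cong h(Z)$.
\end{proof}

\section{Families along the Tangent Cone}\label{sec:families}

Suppose $k$ is infinite and $d\ge2$, and fix $t\in k^{d-1}$. We consider the quotient map
\[
\lambda\colon G\to K:=G/(\bar x_1-1,\ \bar x_2-t_2,\ \dots,\ \bar x_d-t_d).
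\]
As $G$ is a finite extension of $k[\bar x_1,\dots,\bar x_d]$, the dimension $n$ of the $k$-algebra $K$ satisfies $1\le n\le n_0$, where $n_0:=\dim_kG/(\bar x_1,\dots,\bar x_d)$. For $a\in\m$ we write $\lambda(a)$ for the image of its class in $\m/\m^2$.

We regard $K\cong k^n$ as an $R$-module annihilated by $\m$, and we choose a minimal surjection $R^n\to K$, $v\mapsto\bar v$. The map $\m R^n\to K$, $av\mapsto\lambda(a)\bar v$, defines a class $\xi\in\Ext^1_R(K,K)$. By pushout we obtain the corresponding extension
\begin{equation}\label{eq:ext}
0\to K\xrightarrow{\ i\ }M_t\xrightarrow{\ p\ }K\to0.
\end{equation}
An element $a\in\m$ acts on $M_t$ as $i\circ\lambda(a)\circ p$. In particular $y$ acts as $i\circ p$, and each $w_j(t)$ acts as zero. If $\xi_1,\dots,\xi_r$ is the basis of $A^1=(\m/\m^2)^*$ dual to $x_1,\dots,x_r$, then
\begin{equation}\label{eq:xi}
\xi=\xi_1\otimes1+\sum_{j\ge2}\xi_j\otimes\lambda(x_j)\ \in\ A^1\otimes\End_k(K).
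\end{equation}

\begin{lem}\label{lem:cone}
We have $\xi^2=0$, and the cone of $y\colon M_t\to M_t$ is isomorphic to $K\oplus K[1]$.
\end{lem}

\begin{proof}
The module $\Omega^2K$ is generated by the elements $z\otimes v\in R^r\otimes R^n$ with $\sum_jz_jx_j=0$. Here all $z_j$ lie in $\m$. Lifting $\xi$ to the free modules shows that $\xi^2$ is represented, up to sign, by
\[
z\otimes v\ \mapsto\ \sum_j\lambda(z_j)\lambda(x_j)\,\bar v.
\]
This vanishes, since $\sum_j\bar z_j\bar x_j=0$ in $G$ and $\lambda$ is a ring homomorphism.

The octahedral axiom for $y=i\circ p$ gives a distinguished triangle $K[1]\to C\to K\to K[2]$, where $C$ is the cone of $y$ and the last map is $\pm\xi^2$. So this triangle splits.
\end{proof}

\begin{lem}\label{lem:nosummand}
The object $k$ is not a direct summand of $M_t$ in $\T$.
\end{lem}

\begin{proof}
Suppose $a\colon k\to M_t$ and $b\colon M_t\to k$ satisfy $ba=\mathrm{id}$. By Theorem~\ref{thm:split} we may write $pa=v+u$ with $v\in K$ and $u\in I^0\otimes K$. Now $0=\xi pa=\xi v+\xi u$, where $\xi v\in A^1\otimes K$ and $\xi u\in I^1\otimes K$. Hence $\xi v=0$, and $v=0$ by \eqref{eq:xi}. So $pa$ has entries in $I$. In the same way, $(bi)[1]\circ\xi=0$ shows that $bi$ has entries in $I$.

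Let $g\in\cS^m$ with $m>d$. As $I^m=0$ we have $gbi=0$, so $gb=g'p$ for some $g'\colon K\to k[m]$. Then $g=gba=g'pa$ lies in $I^m=0$. Thus $A^m=\cS^m=0$, which is impossible as $R$ is not regular.
\end{proof}

\begin{prp}\label{prp:direction}
The MCM module $\Omega^dM_t$ has direction $t$.
\end{prp}

\begin{proof}
By Lemmas~\ref{lem:cone} and~\ref{lem:nosummand} and Corollary~\ref{cor:euler}, the element $y$ acts non-trivially on $M_t$ in $\T$. As $\Omega^dM_t\cong M_t[-d]$ in $\T$, this means $y\notin\mathfrak a(\Omega^dM_t)$. The elements $w_j(t)$ annihilate $M_t$.
\end{proof}

\subsection{Growth of Syzygies}

To obtain infinitely many multiplicities we need a lower bound that is uniform in $t$.

\begin{lem}\label{lem:syz}
For any non-free summand $Y$ of $\Omega^dM_t$ and any $j\ge0$ we have
\[
j+1\le\mu(\Omega^{2j+1}Y)\le2n_0\,b_{d+2j+1}.
\]
\end{lem}

\begin{proof}
The upper bound follows from \eqref{eq:ext}. For the lower bound consider the free left $A$-module $P:=\Ext_R^*(K,k)=A\otimes K^*$, and let $\delta\colon P\to P$ be precomposition with $\xi$. Then $\delta^2=0$ by Lemma~\ref{lem:cone}.

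We claim that $\ker\delta=\delta P$. Filter $A$, and hence $P$, as in Proposition~\ref{prp:pbw}. Then $\delta$ raises the filtration by at most one. The induced map $\bar\delta$ on $\gr P$ is right multiplication by \eqref{eq:xi}. Choose a homogeneous basis of the Lie algebra $\pi$ containing $\xi_1,\dots,\xi_r$, and let $A'\subseteq\gr A$ be the subalgebra generated by the basis elements other than $\xi_1$. Then $\gr A=A'\oplus A'\xi_1$. The map $\sigma(a+a'\xi_1):=a'$, extended to $\gr P$, satisfies $\sigma\bar\delta+\bar\delta\sigma=\mathrm{id}$. So $\bar\delta$ is exact, and the claim follows by induction on the filtration degree.

Now \eqref{eq:ext} gives an exact sequence of graded left $A$-modules
\[
0\to P/\delta P\to\Ext_R^*(M_t,k)\to\ker\delta\to0.
\]
By the claim, both outer terms embed in $P$ up to a shift. Corollary~\ref{cor:growth} therefore applies to every non-zero homogeneous $v\in\Ext^*_R(M_t,k)$: the elements $\eta_1^a\eta_2^{j-a}v$ for $0\le a\le j$ are linearly independent.

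Up to a shift, $\Ext_R^{\ge1}(Y,k)$ is an $A$-submodule of $\Ext_R^*(M_t,k)$. Taking $v\ne0$ in $\Ext^1_R(Y,k)$ we obtain $\dim\Ext_R^{2j+1}(Y,k)\ge j+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $d\ge2$. By Proposition~\ref{prp:direction} and Lemma~\ref{lem:direction}, each $\Omega^dM_t$ has an indecomposable summand $Y_t$ of direction $t$. This summand is MCM and not free. It is locally free on the punctured spectrum, since $M_t$ has finite length.

Fix $j\ge0$. By Proposition~\ref{prp:sing} the modules $\Omega^{2j+1}Y_t$ are indecomposable and have direction $t$. So they are pairwise non-isomorphic. By Lemma~\ref{lem:syz} and \eqref{eq:mult} their multiplicities lie in a finite set of integers greater than $j$. Hence $|k|$ of them have the same multiplicity. As $j$ is arbitrary, this proves the theorem for $d\ge2$.

Suppose $d=1$. A minimal reduction of $\m$ gives an artinian Gorenstein quotient of length $e(R)$ and embedding dimension at least two. Thus $e(R)\ge4$. A one-dimensional Cohen--Macaulay local ring with $e(R)\ge4$ and $k$ infinite has, for arbitrarily large $N$, at least $|k|$ pairwise non-isomorphic indecomposable MCM modules of constant rank $N$ \cite[Chapter 4]{LW12}. This gives the assertion.

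Finally suppose $d=0$. Choose linearly independent $\xi_1,\xi_2\in A^1$, and let $J$ be a Jordan block of size $N$ with eigenvalue $t\in k$. Consider the self-extension of $k^N$ with class $\xi_1\otimes1+\xi_2\otimes J$. A homomorphism between two such modules induces a matrix on their tops that intertwines the Jordan blocks. So these modules of length $2N$ are indecomposable and pairwise non-isomorphic.
\end{proof}

\section{Curve Sections and Minimal Multiplicity}\label{sec:curves}

We now drop the Gorenstein hypothesis. Suppose $k$ is infinite and $d\ge2$, and keep the notation of Section~\ref{sec:directions}. We consider the chart
\[
B:=R[\m/y]\subseteq R[1/y]
\]
of the blow-up of $\m$, which satisfies $\m B=yB$. As $x_1,\dots,x_d$ generate a reduction of $\m$, the ring $B$ is finite over $R[U]=R[U_2,\dots,U_d]$, where $U_i$ acts as $x_i/y$.

Moreover, $B/yB$ is the degree zero part of $G[1/\bar y]$, so it is a finite extension of $k[U]$. By generic freeness there is a non-zero $g\in k[U]$ such that $(B/yB)[1/g]$ is free over $k[U][1/g]$, of some rank $n\ge1$.

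Fix $t\in k^{d-1}$ with $g(t)\ne0$. We write $w_i:=w_i(t)$ and $\varepsilon_i:=U_i-\tilde t_i$, so that $w_i=y\varepsilon_i$ in $B$. Let $B'$ be the localization of $B$ at the maximal ideal $(\m,\varepsilon_2,\dots,\varepsilon_d)$ of $R[U]$. Then $y,\varepsilon_2,\dots,\varepsilon_d$ is a regular sequence on $B'$, and hence so is any permutation of it. We put
\[
R':=R/(w_2,\dots,w_d)\qquad\text{and}\qquad Q_t:=B'/(\varepsilon_2,\dots,\varepsilon_d).
\]
The ring $Q_t$ is finite over $R'$, the element $y$ is a non-zero-divisor on both rings, and $Q_t[1/y]=R'[1/y]$. Thus
\[
R'\subseteq Q_t\subseteq R'[1/y],\qquad\m Q_t=yQ_t,\qquad Q_t/yQ_t\cong k^n.
\]

\begin{lem}\label{lem:lift}
For each $i\in\{2,\dots,d\}$ there is an exact sequence of $R$-modules
\[
0\to Q_t\xrightarrow{\ \alpha\ }N_i\xrightarrow{\ \gamma\ }Q_t\to0
\]
such that $w_i$ acts on $N_i$ as $\alpha\gamma$ and $w_j$ acts as zero for $j\ne i$.
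\end{lem}

\begin{proof}
Let $\hat Q$ be the quotient of $B'$ by $\varepsilon_i^2$ and all $\varepsilon_j$ with $j\ne i$. By regularity we have an exact sequence
\[
0\to Q_t\xrightarrow{\ \varepsilon_i\ }\hat Q\to Q_t\to0.
\]
Choose minimal generators $q_1,\dots,q_n$ of the $R$-module $Q_t$ and lifts $\hat q_1,\dots,\hat q_n\in\hat Q$. Let $N_i$ be the $R$-submodule generated by these lifts, and let $\gamma\colon N_i\to Q_t$ be the projection. We claim that $\ker\gamma=y\varepsilon_iQ_t$.

The right-hand side is generated by the elements $w_i\hat q_l$, so it lies in $\ker\gamma$. Conversely, let $z=\sum_la_l\hat q_l\in\ker\gamma$. By minimality all $a_l$ lie in $\m$, so $z\in\m\hat Q=y\hat Q$. Write $z=yz'$. As $y$ is a non-zero-divisor on $Q_t$, the element $z'$ maps to zero in $Q_t$. Hence $z\in y\varepsilon_iQ_t$, which proves the claim.

The map $\alpha(q):=y\varepsilon_iq$ is injective and has the required properties.
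\end{proof}

\begin{prp}\label{prp:curve}
If $R$ does not have minimal multiplicity, then $X_t:=\Omega_R^{d-1}Q_t$ is an MCM module of direction $t$.
\end{prp}

\begin{proof}
The module $Q_t$ has depth one, so $X_t$ is MCM. The elements $w_i$ annihilate $Q_t$. We assume $y\in\mathfrak a(X_t)$ and show that $R$ has minimal multiplicity.

Let $\nu_i\in\Ext^1_R(Q_t,Q_t)$ be the class of the extension in Lemma~\ref{lem:lift}, and let $\nu:=\nu_2\cdots\nu_d$. We compute $\Ext_R^*(R',-)$ from the Koszul complex on $w_2,\dots,w_d$. Then $\Ext_R^*(R',Q_t)$ is the exterior algebra over $Q_t$ on generators $e_2,\dots,e_d$. By Lemma~\ref{lem:lift}, the connecting homomorphism of $\nu_i$ is multiplication by $\pm e_i$. Therefore restriction along $R'\to Q_t$ sends $\nu$ to
\begin{equation}\label{eq:unit}
\pm1\in Q_t\cong\Ext_R^{d-1}(R',Q_t).
\end{equation}

Let $\rho\colon X_t\to Q_t$ represent $\nu$. By assumption $y\rho$ factors through a free module. So
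\[
y\nu=\sum_l(q_l)_*\varphi_l
\]
for certain $\varphi_l\in\Ext_R^{d-1}(Q_t,R)$ and $q_l\in Q_t=\Hom_R(R,Q_t)$.

Since $w_2,\dots,w_d$ is a regular sequence, there is an isomorphism $\Ext_R^{d-1}(-,R)\cong\Hom_{R'}(-,R')$ of functors on $R'$-modules. Every $R'$-linear map $Q_t\to R'$ is multiplication by an element of the conductor $\mathfrak c:=\{a\in R'\mid aQ_t\subseteq R'\}$. Thus each $\varphi_l$ restricts to an element of $\mathfrak c\subseteq R'\cong\Ext_R^{d-1}(R',R)$. Together with \eqref{eq:unit} this gives $y\in\mathfrak cQ_t=\mathfrak c$.

It follows that $\m Q_t=yQ_t\subseteq R'$. Hence $\m^2R'\subseteq y^2Q_t\subseteq yR'$, that is, $\m^2\subseteq(x_1,\dots,x_d)$. So $e(R)$, the length of $R/(x_1,\dots,x_d)$, equals $1+\mu(\m)-d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minmult}]
There are $|k|$ points $t$ with $g(t)\ne0$. By Proposition~\ref{prp:curve} and Lemma~\ref{lem:direction}, the modules $X_t$ have pairwise non-isomorphic indecomposable summands. The exact sequence $0\to Q_t\xrightarrow{y}Q_t\to k^n\to0$ shows that $\mu(X_t)\le n\cdot\mu(\Omega^{d-1}k)$. By \eqref{eq:mult}, only finitely many multiplicities occur among these summands.
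\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minmult}]
For infinite $k$ this follows from Theorem~\ref{thm:minmult}. Suppose $k$ is finite and $R$ has finite type. Let $X$ be the direct sum of the indecomposable MCM modules, one from each isomorphism class.

Choose a tower of finite \'etale local extensions $R_j$ of $R$ whose residue fields have infinite union. Then $R_\infty:=\bigcup_jR_j$ is a noetherian local ring, flat over $R$, with maximal ideal $\m R_\infty$. It is Cohen--Macaulay with the same dimension, multiplicity, and embedding dimension as $R$.

Every MCM module over $R_\infty$ is extended from an MCM module $Y$ over some $R_j$. By separability, $Y$ is a summand of $R_j\otimes_RY$. So every MCM module over $R_\infty$ is a summand of a finite direct sum of copies of $R_\infty\otimes_RX$. Over a local ring, only finitely many indecomposables arise as summands of the powers of a fixed module \cite[Theorem 2.2]{LW12}. Thus $R_\infty$ has finite type, and Theorem~\ref{thm:minmult} shows that it has minimal multiplicity.
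\end{proof}

\begin{thebibliography}{BGS87}
\small
\bibitem[ADS93]{ADS93} M.~Auslander, S.~Ding, and \O.~Solberg. Liftings and weak liftings of modules. \emph{J. Algebra} 156, 1993.
\bibitem[Avr98]{Avr98} L.~L. Avramov. Infinite free resolutions. In \emph{Six Lectures on Commutative Algebra}, Progr. Math. 166. Birkh\"auser, 1998.
\bibitem[AV07]{AV07} L.~L. Avramov and O.~Veliche. Stable cohomology over local rings. \emph{Adv. Math.} 213, 2007.
\bibitem[BF22]{BF22} U.~Bauer and B.~Fluhr. Relative interlevel set cohomology categorifies extended persistence diagrams. arXiv:2205.15275, 2022.
\bibitem[BC92]{BC92} D.~J. Benson and J.~F. Carlson. Products in negative cohomology. \emph{J. Pure Appl. Algebra} 82, 1992.
\bibitem[Buc21]{Buc21} R.-O. Buchweitz. \emph{Maximal Cohen--Macaulay Modules and Tate Cohomology}. Math. Surveys Monogr. 262. AMS, 2021.
\bibitem[BGS87]{BGS87} R.-O. Buchweitz, G.-M. Greuel, and F.-O. Schreyer. Cohen--Macaulay modules on hypersurface singularities II. \emph{Invent. Math.} 88, 1987.
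\bibitem[Die87]{Die87} E.~Dieterich. The Auslander--Reiten quiver of an isolated singularity. In \emph{Singularities, Representation of Algebras, and Vector Bundles}, Lecture Notes in Math. 1273. Springer, 1987.
\bibitem[EH88]{EH88} D.~Eisenbud and J.~Herzog. The classification of homogeneous Cohen--Macaulay rings of finite representation type. \emph{Math. Ann.} 280, 1988.
\bibitem[FP21]{FP21} D.~Faenzi and J.~Pons-Llopis. The Cohen--Macaulay representation type of projective arithmetically Cohen--Macaulay varieties. \emph{\'Epijournal G\'eom. Alg\'ebrique} 5, 2021.
\bibitem[Her78]{Her78} J.~Herzog. Ringe mit nur endlich vielen Isomorphieklassen von maximalen, unzerlegbaren Cohen--Macaulay-Moduln. \emph{Math. Ann.} 233, 1978.
\bibitem[HL03]{HL03} C.~Huneke and G.~J. Leuschke. Local rings of countable Cohen--Macaulay type. \emph{Proc. Amer. Math. Soc.} 131, 2003.
\bibitem[Kn\"o87]{Kno87} H.~Kn\"orrer. Cohen--Macaulay modules on hypersurface singularities I. \emph{Invent. Math.} 88, 1987.
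\bibitem[KLT20]{KLT20} T.~Kobayashi, J.~Lyle, and R.~Takahashi. Maximal Cohen--Macaulay modules that are not locally free on the punctured spectrum. \emph{J. Pure Appl. Algebra} 224, 2020.
\bibitem[Kra07]{Kra07} H.~Krause. Derived categories, resolutions, and Brown representability. In \emph{Interactions between Homotopy Theory and Algebra}, Contemp. Math. 436. AMS, 2007.
\bibitem[LW12]{LW12} G.~J. Leuschke and R.~Wiegand. \emph{Cohen--Macaulay Representations}. Math. Surveys Monogr. 181. AMS, 2012.
\bibitem[Mar96]{Mar96} A.~Martsinkovsky. A remarkable property of the (co)syzygy modules of the residue field of a nonregular local ring. \emph{J. Pure Appl. Algebra} 110, 1996.
\bibitem[Sto14]{Sto14} B.~Stone. Super-stretched and graded countable Cohen--Macaulay type. \emph{J. Algebra} 401, 2014.
\bibitem[Yos90]{Yos90} Y.~Yoshino. \emph{Cohen--Macaulay Modules over Cohen--Macaulay Rings}. London Math. Soc. Lecture Note Ser. 146. Cambridge University Press, 1990.
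\end{thebibliography}

\appendix

\section{General Facts on Singularity Categories}\label{app:sing}

Let $R$ be Gorenstein. The \emph{singularity category} $\T$ is the Verdier quotient of the bounded derived category of $R$ by the perfect complexes. The following statements are in \cite{Buc21}, apart from the last, which is due to Herzog \cite{Her78}.

\begin{prp}\label{prp:sing}
\leavevmode
\begin{enumerate}
\item The natural functor from the stable category of MCM modules to $\T$ is an $R$-linear equivalence, and $\Omega M\cong M[-1]$ in $\T$ for every module $M$.
\item The groups $\Hom_\T(M,N[n])$ are computed by a complete resolution of $M$. The natural map $\Ext_R^n(M,N)\to\Hom_\T(M,N[n])$ respects composition and is bijective for $n>d$.
\item If $Y$ is an indecomposable non-free MCM module, then so is $\Omega Y$.
\end{enumerate}
\end{prp}

\begin{prp}\label{prp:duality}
There is a linear form $\tr\colon\cS^{d-1}\to k$ such that $(u,v)\mapsto\tr(uv)$ is a perfect pairing $\cS^{d-1-n}\times\cS^n\to k$ for every $n$.
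\end{prp}

\begin{proof}
The algebra $\cS$ does not change under completion, so we may assume that $R$ is complete. Let $X$ be an MCM module that is locally free on the punctured spectrum. Auslander--Reiten duality \cite[Lemma 3.10]{Yos90} identifies $\Hom_\T(Y,X[d-1])$ with the Matlis dual of $\Hom_\T(X,Y)$, naturally in $Y$. We apply this to $X\cong k$ and let $\tr$ be the form corresponding to $\mathrm{id}_k$. By naturality, the duality for $Y=k[n]$ is the stated pairing.
\end{proof}

\begin{lem}\label{lem:bound}
We have $\dim\cS^n\le b_n+b_{d-1-n}$ for all $n$.
\end{lem}

\begin{proof}
Let $F$ be a minimal free resolution of $k$. As $R$ is Gorenstein, there is a quasi-isomorphism $F\to\Hom_R(F,R)[d]$. Its mapping fibre is a complete resolution of $k$, whose term in homological degree $n$ is $F_n\oplus F_{d-1-n}^*$.
\end{proof}

\section{General Facts on Ext Algebras}

The following consequence of the theorems of Milnor--Moore, Andr\'e, and Sj\"odin holds for any local ring, in any characteristic; see \cite[Section 10.2]{Avr98}.

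\begin{prp}\label{prp:pbw}
The algebra $A=\Ext^*_R(k,k)$ is the universal enveloping algebra of a graded Lie algebra $\pi=\bigoplus_{n\ge1}\pi^n$ with $\pi^1=A^1$. For the filtration of $A$ by word length in $\pi$ we have
\[
\gr A\cong\mathrm{Sym}(\pi^{\mathrm{even}})\otimes\Lambda(\pi^{\mathrm{odd}}).
\]
Moreover, $\dim\pi^2$ is the minimal number of relations in a minimal presentation of $\hat R$ as a quotient of a regular local ring.
\end{prp}

\begin{cor}\label{cor:growth}
If $R$ is not a hypersurface, then there are $\eta_1,\eta_2\in A^2$ with the following properties. The element $\eta_1$ is neither a left nor a right zero divisor. For every non-zero homogeneous element $v$ of a free graded left $A$-module and every $j\ge0$, the elements $\eta_1^a\eta_2^{j-a}v$ for $0\le a\le j$ are linearly independent.
\end{cor}

\begin{proof}
We have $\dim\pi^2\ge2$, so we may choose linearly independent $\eta_1,\eta_2\in\pi^2$. Then $\gr A$ is free over the central polynomial subalgebra $k[\eta_1,\eta_2]$. Both claims follow by considering leading terms.
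\end{proof}

\end{document}
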